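# The optimal gap below one for log canonical thresholds on smooth varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kollár's conjecture that the largest log canonical threshold smaller than one of a holomorphic function in $n$ variables is that of $x_1^2+x_2^3+x_3^7+x_4^{43}+\cdots$, with exponents given by Sylvester's sequence.

## 1. Introduction

The log canonical threshold is a basic measure of the singularities of a hypersurface. If $f$ is a nonzero holomorphic germ vanishing at $0\in\mathbf C^n$, then $\operatorname{lct}(f)$ is the supremum of those $c$ for which $|f|^{-2c}$ is locally integrable. It is a rational number in $(0,1]$. In a fixed dimension, the thresholds smaller than $1$ stay away from $1$. In this paper we determine the exact size of this gap.

Put $u_0=1$ and $u_{j+1}=u_j(u_j+1)$, so that
$$u_1=2,\quad u_2=6,\quad u_3=42,\quad u_4=1806,\quad u_5=3263442,\quad u_6>1.065\cdot10^{13}.$$
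The numbers $u_j+1$ form Sylvester's sequence, and
$$\operatorname{lct}\big(x_1^{u_0+1}+\cdots+x_n^{u_{n-1}+1}\big)=1-1/u_n .$$

**Conjecture 1.1** ([Kol2, §8], [Kol3, §1]). *This is the largest log canonical threshold smaller than one in $n$ variables.*

The cases $n\le2$ are classical, and Kollár proved the case $n=3$ in [Kol1]. For sums of powers of the variables, the conjecture is a theorem on unit fractions due to Curtiss (see [Cur], [Sou]). The existence of some gap in each dimension follows from the ascending chain condition, proved in [dFEM] for smooth varieties and in [HMX] in general. These proofs give no value for the gap. Optimal gaps for surface pairs are computed in [LS] and [HS]. To our knowledge, no case $n\ge4$ of the conjecture appears in the literature. Our main result settles it in every dimension.

**Theorem 1.2.** *If $f$ is a holomorphic germ in $n$ variables with $\operatorname{lct}(f)<1$, then $\operatorname{lct}(f)\le1-1/u_n$.*

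Taking a general element gives the same statement for ideals. In analytic terms, if $|f|^{-2c}$ is locally integrable for $c=1-1/u_n$, then it is so for every $c<1$. There is also a version of the conjecture for singular ambient varieties, which we do not address.

In the proof we degenerate $\mathbf A^n$ along a divisor that computes the threshold, and eliminate the variables one at a time. Eliminating $j$ variables produces a discriminant, whose largest denominator we call $T_j$. To pass from $j$ to $j+1$ we locate the Puiseux roots of polynomials in one variable, a technique from [Mus]. Near the extremal case this gives exactly Sylvester's recursion, so $T_j\le u_j$ implies $T_{j+1}\le u_{j+1}$. In the other cases we recover the inequality $T_J\le u_J$ at a later level $J$. For this we bound denominators by the rank of a monodromy representation, as in [FM], and then bound this rank by a volume.

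Section 2 sets up the degeneration and proves an extension lemma. Section 3 treats discriminants and the one-variable recursion. Section 4 contains the bound on the rank and three volume estimates. We combine these in Section 5.

## 2. Degeneration along a divisor computing the threshold

By a *valuation* of a complex function field we mean a positive rational multiple of a divisorial valuation. It is *over* a subfield if it is trivial on that subfield. We put $\nu^-(h)=\min\{0,\nu(h)\}$. For a rational differential form $\beta$, we denote by $\nu(\beta)$ its order with respect to a basis of logarithmic forms along the divisor. This order does not change under field extensions.

Let $\nu$ be a valuation of $K(y)$, and $\beta$ a form of top degree on $K$. Over an algebraic closure of the completion of $K$, $\nu$ is the Gauss valuation of a disc $\{\nu(y-b)\ge\rho\}$. The *depth* $\rho$ of the disc equals $\nu(dy\wedge\beta)-\nu(\beta)$, and
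$$\nu\Big(p\prod_i(y-b_i)\Big)=\nu(p)+\sum_i\min\{\rho,\nu(b-b_i)\}.\tag{1}$$

**Lemma 2.1.** *If Theorem 1.2 is false, then for some $n\ge7$ there is an ideal in $\mathbf C[x_1,\dots,x_n]$, cosupported at the origin, with threshold $c=1-\varepsilon$ and $0<\varepsilon<1/u_n$.*

*Proof.* Suppose $\operatorname{lct}(f)=1-\varepsilon$ with $0<\varepsilon<1/u_n$, and let $b=\lfloor1/\varepsilon\rfloor+1$. Then $f+x_{n+1}^b$ has threshold $1-\varepsilon+1/b$, and $0<\varepsilon-1/b<1/u_{n+1}$. Hence we may assume $n\ge7$. Finally, the thresholds of $(f)+(x_1,\dots,x_n)^m$ converge to $\operatorname{lct}(f)$. See [Kol3] for both facts. ∎

For the rest of the paper we fix such an ideal and a general element $f$ of it. By [Xu] and [LX], $c$ is computed by a Kollár component $E$ over the origin. This means in particular that the Rees algebra of $\operatorname{ord}_E$ is finitely generated, and its associated graded ring is klt. Put $N=\operatorname{ord}_E(f)$ and
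$$\mathcal X=\operatorname{Spec}\bigoplus_{i\in\mathbf Z}\{h\mid\operatorname{ord}_E(h)\ge i\}\,s^{-i},\qquad X_0=\{s=0\},\qquad K_0=\mathbf C(X_0).$$
Let $t=s^N$ and $v=\operatorname{ord}_{X_0}/N$, so that $v(f)=v(t)=1$.

The *leading coefficient* of a function or relative form $h$ is $\bar h=(h/t^{v(h)})|_{X_0}$. We write $z=\bar f$. The form $dx_1\wedge\dots\wedge dx_n$ has order $c$, and its leading coefficient $\omega$ generates the canonical sheaf of $X_0$. Thus $X_0$ is canonical and $(\mathcal X,X_0)$ is log canonical.

Let $\nu$ be a valuation of $K_0$. On a suitable model it is given by the intersection of $X_0$ with another divisor. For small rational $\delta>0$, we obtain monomial valuations $v_\delta$ such that $v_\delta(h)=v(h)+\delta\nu(\bar h)$ for any prescribed finite set of functions and forms. The log canonicity of $f^c$ gives
$$\nu(\omega)\ge c\,\nu(z).\tag{2}$$
Moreover, $\nu(\omega)>0$ if $\nu$ has a center on $X_0$.

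Let $w_1\ge\dots\ge w_n>0$ be the orders of the elementary divisors of the lattice spanned by the $dx_i$ in the relative differentials at the generic point of $X_0$. Put
$$\alpha_j=\sum_{i\le j}w_i,\qquad a_j=\sum_{i>j}w_i,\qquad \tau_j=1-\alpha_j=a_j+\varepsilon .$$
We take general linear coordinates. Then $dx_{j+1}\wedge\dots\wedge dx_n$ has order $a_j$, and we denote its leading coefficient by $\omega_j$.

Let $K_j$ be the algebraic closure in $K_0$ of the residue field of $\mathbf C(s,x_{j+1},\dots,x_n)$. It has transcendence degree $n-j$, and $\omega_j$ is a form of top degree on it. Lifting a transcendence basis adapted to these fields, we identify the completed local ring of $\mathcal X$ along $X_0$ with $K_0[[s]]$. Each $x_i$ becomes an algebraic series in $K_{i-1}[[s]]$.

For $i\le j$, the differential of $x_i$ over $K_j$ has order $\ge w_j$, with equality if $i=j$. Therefore $x_i$ is congruent modulo $t^{w_j}$ to an element of $K_j[s]$. If $y_j$ is the coefficient of $t^{w_j}$ in $x_j$, then
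$$\omega_{j-1}=dy_j\wedge\omega_j .$$
We have $K_0=K_1(y_1)$, and we may assume that $x_1\in K_1[s]+y_1t^{w_1}$. Hence $z$ is a polynomial in $y_1$ over $K_1$, of degree $d\le1/w_1$. By (2) at $y_1=\infty$, we have $d\ge2$. The derivation $\partial_1=\partial/\partial x_1$ lowers $v$ by at most $w_1$, and $v(\partial_1^if)=1-iw_1$ for $i\le2$.

For $j\ge1$, consider the polynomial ring $\mathcal O_j=K_j[[s]][x_1,\dots,x_j]\subset K_0[[s]]$. Let $B_j=\operatorname{Spec}(K_j\cdot\mathcal O(X_0))$. This is a localization of $X_0$, and a $j$-dimensional variety over $K_j$.

The leading coefficients of elements of $\mathcal O_j$ are exactly the nonzero regular functions on $B_j$. Indeed, invert in $\mathcal O(\mathcal X)$ the elements of order zero that lie in $\mathbf C(s,x_{j+1},\dots,x_n)$, and complete along $s$. The resulting ring has reduction $\mathcal O(B_j)$, and it contains $\mathcal O_j$ by Hensel's lemma. We put
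$$\deg_j\phi=\min\{v(h)\mid h\in\mathcal O_j,\ \bar h=\phi\}.$$
Note that $\deg_jz\le1$ and $\deg_jy_j=w_j$, and that $\deg_j\phi<w_j$ implies $\phi\in K_j$.

A finite set $\Psi$ of nonconstant generators of $\mathcal O(B_j)$ defines a nef and big $\mathbf Q$-divisor $L$ on a projective model of $B_j$, by
$$\nu(L)=\max_{\psi\in\Psi}\big(-\nu^-(\psi)/\deg_j\psi\big).$$
Its support is the whole locus at infinity. We enlarge $\Psi$ whenever convenient.

**Lemma 2.2.** *Let $\phi\in\mathcal O(B_j)$ be nonzero and $b\ge0$. If $\nu(\phi\omega)\ge-b\,\nu(L)$ for every valuation $\nu$ over $K_j$, then $\deg_j\phi\le b-\alpha_j$.*

*Proof.* After increasing $b$ slightly, we may assume that it is rational and that all the inequalities are strict. Adjoining a root of $s$ does not change degrees, so we may assume $Nb\in\mathbf Z$.

Choose $h_\psi\in K_j[s,x_1,\dots,x_j]$ computing $\deg_j\psi$, and a sufficiently divisible $M$. Take a log resolution $Y\to\mathbf A^{j+1}_{K_j}$ of $s$ and of the ideal generated by $t^M$ and the $h_\psi^{M/\deg_j\psi}$, on which $v$ is given by a divisor $E'$. Let $G$ be $b/M$ times the divisor of this ideal, and put
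$$D=K_{Y/\mathbf A^{j+1}}-\lfloor G\rfloor-\operatorname{div}(s).$$
Local vanishing [Laz, Thm. 9.4.1] gives $H^1(Y,D)=0$. By adjunction,
$$\big(D+E'+N(b-\alpha_j)\operatorname{div}(s)\big)|_{E'}=\operatorname{div}(\omega)+\lceil bL\rceil .$$
Thus $t^{b-\alpha_j}\phi$ is a section of $\mathcal O_{E'}(D+E')$, and it lifts to $Y$. The lift is a polynomial, since $D+E'\le K_{Y/\mathbf A^{j+1}}$. ∎

**Remark 2.3.** For rational $\rho<w_j$, the same proof applies to the polynomial ring obtained by centering $x_1,\dots,x_j$ and dividing them by $t^\rho$. Degrees are then computed in this ring, and $\alpha_j$ becomes $\alpha_j-j\rho$.

**Lemma 2.4.** *Let $\psi\in\mathcal O(B_j)\smallsetminus K_j$, and let $b\ge0$ be rational with $\deg_j\psi+b-\alpha_j<w_j$. Call $\phi\in K_0$ admissible if $\nu(\phi\omega)\ge b\,\nu^-(z)$ for all $\nu$ over $K_j(\psi)$, with strict inequality when $\nu$ has a center on $B_j$. If $1$ is admissible, then every admissible function lies in $K_j(\psi)$, and*
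$$\nu(\omega)\ge\nu^-(\psi)+b\,\nu^-(z)\quad\text{for all $\nu$ over }K_j.$$

*Proof.* Take a smooth projective model $Y$ of $B_j$, with simple normal crossings at infinity, on which $\psi$ and $z$ give morphisms to $\mathbf P^1$. For small rational $\delta>0$, let
$$\mathcal E=\psi_*\mathcal O_Y\big(K_Y+\lceil b\,(z)_\infty+\delta L\rceil\big).$$
Kawamata–Viehweg vanishing gives $H^1(\mathbf P^1,\mathcal E)=0$, so $\mathcal E(1)$ is globally generated. If $\phi\omega$ is a section of $\mathcal E(1)$, then Lemma 2.2 gives
$$\deg_j\phi\le\deg_j\psi+b+\delta-\alpha_j<w_j,$$
so $\phi\in K_j$. The generic fiber of $\mathcal E$ contains $\phi\omega$ for every admissible $\phi$. Hence $\mathcal E$ has rank one, and $\omega$ is a section of $\mathcal E(1)$. Now let $\delta\to0$. ∎

We will use the following results from [GKKP, Thms. 1.4 and 1.5]. Reflexive forms on a klt variety extend regularly to a resolution. Reflexive logarithmic forms on a log canonical pair extend with logarithmic poles to a log resolution.

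**Lemma 2.5.** *Let $\kappa\supset\mathbf C$ be a field, $\theta>0$ rational, and $\xi\in\kappa[[s^{1/m}]]^n$ an arc with $v(h(\xi))\ge\theta v(h)$ for all $h\in\mathbf C[x_1,\dots,x_n]$. Then every product of $n-i$ of the forms $d\xi_l\in\Omega_{\kappa/\mathbf C}[[s^{1/m}]]$ has order $\ge\theta a_i$.*

*Proof.* The pair $(\xi,s^\theta)$ defines an arc on $\mathcal X$, which lifts to a log resolution. For $|I|=n-i$, the form $t^{-a_i}\,d\log s\wedge dx_I$ is logarithmic on $(\mathcal X,X_0)$, hence on the resolution. Its pull-back to the arc is therefore logarithmic. ∎

## 3. Discriminants and polynomials in one variable

For a valuation $e$ of $K_j(z)$, put
$$\eta_j(e)=e(\omega_j\wedge dz)-\min_{\nu|e}\nu(\omega),$$
where $\nu$ runs over the extensions of $e$ to $K_0$. By (2), the relative form $\vartheta_j=\omega/(\omega_j\wedge dz)$ has at most logarithmic poles on the generic fiber. Hence the minimum is attained on a log resolution.

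Let $T_j$ be the largest denominator of $\eta_j(e)$ for $e$ with value group $\mathbf Z$. It is finite by Proposition 4.1 below. Let $\gamma_j=-\eta_j(\operatorname{ord}_{z=\infty})$. By (2), $\gamma_j>0$ and
$$\nu(\omega)\ge(1-\gamma_j)\,\nu^-(z)\quad\text{for all $\nu$ over }K_j.\tag{3}$$
Lemma 2.2 with $\phi=1$ gives
$$1/T_j\le\gamma_j\le\tau_j.\tag{4}$$

We say that level $j$ is *rigid* if the following holds: whenever $\phi\in K_0$ satisfies $\nu(\phi\omega)\ge0$ for all $\nu$ over $K_j(z)$, with strict inequality if $\nu(\omega)>0$, we have $\phi\in K_j(z)$.

**Lemma 3.1.**

i) *If $\tau_j<w_j$, then level $j$ is rigid.*

ii) *Suppose that $\tau_{j+1}<\gamma_j$, and put $y=y_{j+1}$. Then $K_j=K_{j+1}(y)$, and*
$$\nu(\omega)\ge\nu^-(y)+(1-\gamma_j)\,\nu^-(z)\quad\text{for all $\nu$ over }K_{j+1}.\tag{5}$$
*Moreover, every nonconstant $P\in K_{j+1}[y]$ vanishes along some divisor of $B_{j+1}$.*

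*Proof.* For i), apply Lemma 2.4 with $\psi=z$ and $b=0$. For ii), apply it at level $j+1$ with $\psi=y$ and $b=1-\gamma_j$. By (3), all elements of $K_j$ are admissible. If $\phi=1/P$ were regular, then (5) would give $\nu(\phi\omega)\ge\nu^-(\phi)+b\,\nu^-(z)$. By Lemma 2.2 this forces $b\ge\alpha_{j+1}$, a contradiction. ∎

Rigidity says that $\omega$ defines an lc-trivial fibration over a model of $K_j(z)$. Its moduli b-divisor is $-\eta_j$. The moduli b-divisor of an lc-trivial fibration descends to a nef $\mathbf Q$-Cartier divisor on some projective model [FG, Thm. 3.6].

The same conclusion holds when $j=1$ and $d=2$. In this case $\eta_1(e)=\frac12e(\Delta)$, where $\Delta\in K_1[z]$ is the discriminant of the quadratic equation for $y_1$. In particular, $\gamma_1=1/2$.

When $\tau_{j+1}<\gamma_j$, we put $\lambda_j=-\eta_j(\operatorname{ord}_{y=\infty})$, where the valuation is taken over $K_{j+1}(z)$. By (2), $\lambda_j\ge1$. The denominator of $\lambda_j$ is at most $T_j$.

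For a valuation $\nu$ of $K_0$, let $\nu'$ and $\nu''$ be the Gauss extensions of $\nu|_{K_j}$ to $K_j(z)$ with $\nu'(z)=\nu^-(z)$ and $\nu''(z)=0$. We give $\eta_j$ the value $0$ on the trivial valuation.

**Lemma 3.2.** *Suppose that level $j$ is rigid, or that $j=1$ and $d=2$.*

i) *There is a Cartier divisor $A$ on a model of $K_j(z)$ such that for every rational $\delta>0$ we can find $m$ and finitely many $P_l\in K_j[z]$ with*
$$\eta_j(e)=\tfrac1m\min_le(P_l)+\delta\,e(A)\quad\text{for all }e.$$

ii) *We have $\nu(\omega)-\nu(\omega_j)\ge\nu^-(z)-\eta_j(\nu')\ge\nu^-(z)-\eta_j(\nu'')$ for every $\nu$.*

iii) *If $\tau_{j+1}<\gamma_j$, then $\eta_j\ge0$ on all prime divisors of $\operatorname{Spec}K_{j+1}[y,z]$, and in* i) *we may take $P_l\in K_{j+1}[y,z]$.*

*Proof.* A nonconstant polynomial in $z$ is not a unit in $\mathcal O(B_j)\subset K_1[y_1]$. If it is irreducible and vanishes to order $p>0$ along a divisor of $B_j$, then $\eta_j\ge1-1/p\ge0$ at the corresponding point.

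Take $A$ ample on a model to which $-\eta_j$ descends. Change it by a principal divisor so that its trace on $\operatorname{Spec}K_j[z]$ is zero. A multiple $m(\delta A-\eta_j)$ is then generated by sections $P_l$, and these are polynomials. This proves i). As $\delta\to0$, we have $\max_l\deg_z(P_l)/m\to\gamma_j<1$.

By (1), the function $\eta_j$ is therefore nondecreasing in the depth of a disc in the $z$-line, with slopes at most $1$. The disc of $\nu'$ contains both the disc of $\nu|_{K_j(z)}$ and that of $\nu''$. This gives ii).

For iii), only the divisors $P(y)=0$ remain to be checked. Apply ii) to a divisor of $B_{j+1}$ along which $P$ vanishes, as provided by Lemma 3.1. Then argue as in i). ∎

In the setting of iii), we also have $\max_l\deg_y(P_l)/m\to\lambda_j$.

**Proposition 3.3.** *Suppose that level $j$ is rigid and $\tau_{j+1}<\gamma_j$. Let $T\ge T_j$ and $\mu_j=\max\{\lambda_j,1+1/T\}$.*

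i) *We have $\gamma_{j+1}\ge(1-1/\mu_j)\gamma_j$. If $\lambda_j>2$, then also $\tau_{j+1}-w_{j+1}\ge(1-2/\lambda_j)\gamma_j$.*

ii) *If $\lambda_j\le2$, then level $j+1$ is rigid, and $T_{j+1}$ is at most the maximum of $T$ and the numbers*
$$\frac{T(g+g')}{\gcd(g,g')},\qquad g,g'\in\mathbf Z,\quad 1\le g\le(\lambda_j-1)T,\quad 1\le g'\le T.$$
*In particular, $T_{j+1}\le\mu_jT^2$. If $T=u_j$ and $\lambda_j<1+3/T$, then $T_{j+1}\le u_{j+1}$.*

*The assertions in* i) *also hold when $j=1$, $d=2$, $\tau_2<1/2$, and $\lambda_1>2$.*

*Proof.* Write $\lambda=\lambda_j$. We begin with ii). Fix $e$ on $K_{j+1}(z)$ with value group $\mathbf Z$. Then $\eta_{j+1}(e)$ is the maximum of $\eta_j-\rho$ over the discs in the $y$-line, where $\rho$ is the depth.

The maximum is attained at a disc with a rational center. Indeed, given a maximizing disc $D$, let $D'$ be the smallest disc containing all its Galois conjugates. Averaging gives a rational center for $D'$. If $D\ne D'$, then at most half of the roots of each $P_l$ lie in the open subdisc of $D'$ containing $D$. By (1), passing from $D$ to $D'$ lowers $\eta_j$ by at most $\lambda/2\le1$ times the change in depth. So $D'$ is maximizing too.

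On the discs with a fixed rational center, $\eta_j-\rho$ is concave and piecewise linear, with slopes in $[-1,\lambda-1]$. A depth with denominator $q$ gives the value group $\frac1q\mathbf Z$. Varying such depths shows that the two coefficients of each linear piece have a common denominator $\le T$.

If the maximum is attained on a constant piece, its denominator is $\le T$. Otherwise it is attained where two pieces $(g\rho+\beta)/m$ and $(-g'\rho+\beta')/m'$ meet, with integer coefficients and $m,m'\le T$. Its value is then
$$\frac{g'\beta+g\beta'}{g'm+gm'}.$$
This gives the bound. For the last claim in ii), note that $g\le2$ and $u_j$ is even.

Now let $\phi$ be as in the definition of rigidity at level $j+1$. Rigidity at level $j$ gives $\phi\in K_{j+1}(z)(y)$. Over a finite point of the $y$-line, the minimum of $\nu(\omega)$ is $1-\eta_j\in[0,1]$. Over $\infty$ it is $\lambda-1\in[0,1]$. Hence $\phi$ has no poles, and it is constant in $y$.

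We turn to i). If $\lambda=1$, then $T_{j+1}\le T$ and we conclude by (4). Otherwise $\mu_j=\lambda$. For $\nu$ over $K_{j+1}$ with $\nu(y)<0$, Lemma 3.2 ii) gives
$$\nu(\omega)\ge(1-\lambda)\nu(y)+\nu^-(z).$$
Let $i=1$, or $i=2$ if $\lambda>2$. A convex combination with (5) yields
$$\nu(y^{i-1}\omega)\ge\big(1-(1-i/\lambda)\gamma_j\big)\nu^-(z).$$
By (5), this also holds when $\nu(y)\ge0$. The case $i=1$ is the first assertion. The case $i=2$ gives the second, by Lemma 2.2. ∎

## 4. Periods and volumes

Let $\mathcal R_j(q)$ be the $K_j$-vector space of functions with $\deg_j\le q$. For $q\in\frac1N\mathbf Z$, put
$$\ell_j(q)=\frac1N\dim_{K_j}\mathcal O_j/\{v\ge q\}=\int_0^q\dim\mathcal R_j(q')\,dq',\qquad V_j=\limsup_{q\to\infty}\frac{(j+1)!\,\ell_j(q)}{q^{j+1}}.$$

Choose a sufficiently small smooth affine model $U_1$ of $K_1$. We may assume that the series $x_i$ converge locally on $U=U_1\times\mathbf A^1_{y_1}$, and that the leading coefficient of $z\in K_1[y_1]$ is invertible. Over an open subset of a model of $K_j(z)$, the variety $U$ is a locally trivial topological fibration with smooth fibers $Z$. Let $r_j$ be the dimension of the $\mathbf Q$-vector space of germs of periods of $\vartheta_j$ on these fibers. We denote Euler's function by $\varphi$.

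**Proposition 4.1.** *We have $\varphi(T_j)\le r_j$. Moreover, let $\xi_j\in x_j+K_j[s]$ and $\xi_i\in x_i+K_j[s]+K_j[s]x_j$ for $i<j$. Then*
$$r_j\le\tau_1V_j\prod_{i=2}^j\big(1-v(\xi_i)\big).$$

*Proof.* Restrict the family to a general disc transversal to a divisor $e$, with coordinate $\sigma$, and perform semistable reduction. Then $\sigma^{\eta_j(e)}\vartheta_j$ restricts to a nonzero logarithmic form on some component of the special fiber. Such a form has a nonzero cohomology class [Del]. Hence some period is $\sigma^{-\eta_j(e)}$ times a unit in a root of $\sigma$. It follows that $\exp(-2\pi i\eta_j(e))$ is an eigenvalue of the monodromy on the space of periods. This proves the first assertion.

For the second, specialize $K_j$ at a very general point. Let $B$ be the corresponding fiber of $U$, and let $Z=\{z=z_0\}\subset B$ for very general $z_0$. Choose $r=r_j$ rational cycles in $Z$ whose periods are independent over $\mathbf Q$.

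The variety $Z$ is finite over the fiber of $U_1$, and $\vartheta_j$ has trace zero since $d\ge2$. We may therefore assume that the cycles push forward to zero. They then bound chains $\Delta_1,\dots,\Delta_r$ in $B$.

For small $s$, these chains deform to relative cycles of $(\mathbf C^j,\{f=tz_0\})$. For very general $s$ they are independent, since a rational relation would give one between the periods of $\vartheta_j$. The relative cohomology is spanned by polynomial $j$-forms. So there are polynomials $h_1,\dots,h_r$ with
$$\det\Big(\int_{\Delta_a}h_b\,d\xi\Big)\not\equiv0 .$$

Introduce parameters $p_i=t^{1-v(\xi_i)}\tilde p_i$ for $2\le i\le j$, and $\zeta=t\tilde\zeta$, with $(\tilde p,\tilde\zeta)$ near $(0,z_0)$. Put $G=f+\sum_ip_i\xi_i-\zeta$, and move the chains so that their boundaries lie on $\{G=0\}$. Give $\mathcal A=\mathbf C\{s\}[\xi][X]$ the valuation extending $v$ with $v(X)=1$, and define
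$$I(hX^m)=t^{-\alpha_j}\Big(\int_{\Delta_a}hG^m\,d\xi\Big)_{a}\in\mathbf C\{s,\tilde p,\tilde\zeta-z_0\}^r .$$
This map does not lower the order in $t$.

By Stokes' theorem, $\int_{\Delta_a}\partial_i(hG^{m+1})\,d\xi=0$. For $i\ge2$, this shows that the image of $I$ is stable under multiplication by $p_i$. Since $\zeta=f+\sum p_i\xi_i-G$, the image is stable under $\zeta$ as well. It therefore contains the free $\mathbf C[s,p,\zeta]$-module generated by the $I(h_b)$. By Cramer's rule, the order of an element of this module exceeds the least order of its coefficients by a bounded amount. Consequently, the image modulo $t^q$ has dimension at least
$$\frac{rNq^{j+1}}{(j+1)!\prod_{i\ge2}(1-v(\xi_i))}-O(q^j).$$

For $i=1$, Stokes' theorem shows that the kernel of $I$ contains the image of
$$hX^m\mapsto(m+1)h(\partial_1f)X^m+(\partial_1h)X^{m+1}.$$
This map raises $v$ by exactly $\tau_1=1-w_1$, as one sees from the lowest power of $X$ in a leading term. Thus, if $A(q)=\dim\mathcal A/\{v\ge q\}$, the image of $I$ modulo $t^q$ has dimension at most $A(q)-A(q-\tau_1)$. We conclude by summing over $q,q-\tau_1,q-2\tau_1,\dots$, since
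$$A(q)=N\sum_{m\ge0}\ell_j(q-m)\le\frac{N(V_j+o(1))\,q^{j+2}}{(j+2)!}.\qquad∎$$

We now give three estimates for $V_j$. The first is valid without any hypothesis.

Choose a sufficiently divisible $m$, so that the powers of $\mathfrak a=\{h\in\mathbf C[x]\mid v(h)\ge m\}$ are the ideals $\{v\ge pm\}$. Let $\mathbf x\in K_0[[s]]^n$ be the arc given by the series $x_i$. For $\rho\in\{w_1,\dots,w_n\}$, restrict $\mathfrak a$ to a generic $(i-1)$-plane through $\mathbf x+t^\rho\mathbf b$, where $\mathbf b$ is a generic vector. We obtain an ideal in a power series ring in $s$ and $i-1$ further variables. Let $M_i(\rho)$ be its multiplicity divided by $Nm^i$. Put
$$\Pi_j=a_2\cdots a_{j-1},\qquad S_j=\sum_{l>j}\binom{l-1}{j-1}w_l .$$

**Proposition 4.2.** *We have $M_1(\rho)\le\frac1{a_0}\sum_l\min\{\rho,w_l\}$. For $j\ge2$,*
$$V_j\le\frac{(j-1)!}{w_ja_1\Pi_j}\sum_{l\ge j}\binom{l-2}{j-2}M_1(w_l)\le\frac{j!}{a_0a_1\Pi_j}\Big(1+\frac{S_j}{w_j}\Big).$$
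*If $\gamma_2\ge1/6$ and $\rho\le w_2$, then also $M_1(\rho)\le1.2\,\tau_2+2.4\,\rho-0.2$.*

*Proof.* Write a generic $i$-plane through $\mathbf x'=\mathbf x+t^\rho\mathbf b$ as $\pi(\xi-\mathbf x')=0$. Here $\pi=(Q\mid\mathrm{Id})$, and the entries of $Q$ are indeterminates. Let $\xi$ be a Puiseux arc in this plane, and $\delta=v(\xi-\mathbf x')$. Differentiating gives
$$\pi\,d\xi=\pi\,d\mathbf x+t^\rho\pi\,d\mathbf b+(d\pi)(\mathbf x'-\xi).$$
The three terms involve independent differentials. We may use the first term in any final segment of the rows, and one of the other two in the remaining rows. Hence the product of the $n-i$ rows has order at most $\sum_{l>i}\min\{\delta,\rho,w_l\}$. Lemma 2.5 gives
$$\frac{a_i}m\,v(\mathfrak a(\xi))\le\sum_{l>i}\min\{\delta,\rho,w_l\}.$$
For $i=0$, this is the first assertion.

In general, let $\mathfrak n_\rho$ be the ideal on the plane generated by $t^\rho$ and the coordinates centered at $\mathbf x'$. By the valuative criterion, the integral closure of the restriction of $\mathfrak a^{Na_i}$ contains $\prod_{l>i}\mathfrak n_{\min\{\rho,w_l\}}^{Nm}$. For $\rho'\le\rho$, a generic element of $\mathfrak n_{\rho'}$ cuts out a plane of the kind used to define $M_i(\rho')$. Monotonicity and multilinearity of mixed multiplicities give
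$$M_{i+1}(\rho)\le\frac1{a_i}\sum_{l>i}M_i(\min\{\rho,w_l\}).\tag{6}$$

Since the coordinates are general, we may compute these multiplicities on the $j$-plane corresponding to $\mathcal O_j$. In $\mathcal O_j$, the ideal $\mathfrak a+\mathfrak n_{w_j}^{m/w_j}$ has order $m$, and its multiplicity is at most $(m/w_j)Nm^jM_j(w_j)$. Hence $V_j\le M_j(w_j)/w_j$. Iterating (6) gives both bounds for $V_j$.

Finally, let $\beta$ be the Gauss valuation of $f$ in the ring of Remark 2.3 for $j=2$. Then $M_1(\rho)\le\beta$, and $z$ has degree $\le1-\beta$ in this ring. By (3) and Lemma 2.2 with $\phi=1$, we get $\frac56(1-\beta)\ge\alpha_2-2\rho$. The case $\rho=w_2$ follows by continuity. ∎

**Proposition 4.3.** *If $\tau_{j+1}<\gamma_j$, then $V_{j+1}\le V_j/(\gamma_j-\tau_{j+1})$.*

*Proof.* Fix $q$, and let $b\in\mathbf C$ be general. Since $\mathcal R_{j+1}(q)\subset\mathcal R_j(q)$, the restriction of $\mathcal R_{j+1}(q)$ to the fiber $y=b$ has dimension at most $\dim_{K_j}\mathcal R_j(q)$. By (5) and Bertini's theorem,
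$$\nu\big(\omega/(y-b)\big)\ge(1-\gamma_j)\nu^-(z)\quad\text{for all $\nu$ over }K_{j+1}.$$
If $\phi\in\mathcal R_{j+1}(q)$ vanishes on the fiber, Lemma 2.2 gives $\phi/(y-b)\in\mathcal R_{j+1}(q-\gamma_j+\tau_{j+1})$. The assertion follows by iteration. ∎

The last estimate uses Wronskians and movable curve classes. For a related use of differential operators to bound volumes, see [RC].

**Proposition 4.4.** *Suppose that the levels $2,\dots,j-1$ are rigid, and that $\tau_{i+1}<\gamma_i$ for $2\le i\le j-2$. Consider all sequences $\sigma_0=1,\sigma_1,\dots,\sigma_j=\tau_j$ such that*

- *$\sigma_1\ge1/2$, and $\sigma_i\le\tau_i+\tau_j$ for $1\le i<j$;*
- *$\sigma_i\ge\gamma_i$ for $2\le i<j$;*
- *$\sigma_{i+1}\ge(1-1/\lambda_i)\sigma_i$ for $2\le i\le j-2$.*

*If all these sequences are strictly decreasing, then $V_j\le\max\prod_{i=1}^j(\sigma_{i-1}-\sigma_i)^{-1}$, the maximum being taken over them.*

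*Proof.* Fix $q\gg0$ and a basis $(\phi_l)$ of $\mathcal R_j(q)$ adapted to the degree filtration. Its nonconstant elements define $L$ on a smooth projective model $Y$ of $B_j$, with simple normal crossing support $\partial$. Let $N_i$ be the divisor of $\omega_i/\omega_j$ as a section of $\Omega^{j-i}_Y(\log\partial)$. Thus $N_0=K_Y+\partial$ and $N_j=0$.

Let $D$ be a prime divisor on $Y$, with valuation $\nu$. The coefficient of $D$ in $N_i$ is $\nu(\omega_i)$, unless $D\not\subset\partial$ and $\nu$ is nontrivial on $K_i$. In that case it is $\nu(\omega_i)-1$.

*Step 1: the curve class.* The divisor $N_0+\alpha_jL$ is not big. Otherwise, for some $b<\alpha_j$ there would be a section $\psi\omega^m$ of $m(N_0+bL)$. The function $\psi$ would be regular on $B_j$, with
$$\nu(\psi\omega)\ge(1-1/m)\nu(\psi)-b\,\nu(L)$$
for all $\nu$. Lemma 2.2 would then give $\deg_j\psi\le m(b-\alpha_j)<0$.

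The pseudo-effective cone is dual to the cone of movable curves [BDPP]. So there is a movable class $C$ with $L\cdot C=1$ and $N_0\cdot C\le-\alpha_j$. For $i<j$, put $\sigma_i=1+(N_0-N_i)\cdot C$. Then
$$(N_i-N_{i-1})\cdot C\ge\sigma_{i-1}-\sigma_i\quad\text{for }1\le i\le j.$$

*Step 2: upper bounds.* We claim that $N_i+a_iL\ge0$. Outside $\partial$, this follows from [GKKP], since $\omega_i$ is a reflexive form on $X_0$. Along $\partial$, apply Lemma 2.5 to the arc defined by $v_\delta$. Checking on generators of the Rees algebra shows that we may take $\theta=1-\delta\nu(L)$. This gives $\nu(\omega_i)\ge-a_i\nu(L)$, and proves the claim. Hence $\sigma_i\le a_i+\tau_j$.

*Step 3: lower bounds.* The following divisors are pseudo-effective:
$$L+d(N_0-N_1),\qquad N_0-N_i+(1-\gamma_i)L,\qquad N_0-N_i+L+\lambda_i(N_i-N_{i+1}).$$
For the first, apply (1) to $z\in K_1[y_1]$. For the other two, let $P=\sum_bP^{(b)}z^b$ be a general combination of the polynomials in Lemma 3.2. For each nonzero $P^{(b)}$, part ii) of that lemma gives
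$$\nu(\omega)-\nu(\omega_i)+\tfrac1m\nu(P^{(b)})+(1-\tfrac bm)\nu(L)\ge-\delta\nu'(A).$$
The right side is nonzero for only finitely many $D$.

Taking $b=\deg_zP$ and letting $\delta\to0$ treats the second divisor. For the third, take $P^{(b)}$ of maximal degree in $y$, with leading coefficient $p$. By (1),
$$\nu(P^{(b)})\le\nu(p)+\deg_y(P)\big(\nu(\omega_i)-\nu(\omega_{i+1})\big),$$
and we again let $\delta\to0$.

These inequalities control all coefficients, except at those $D\not\subset\partial$ whose valuation is trivial on $K_1$, $K_i$, or $K_{i+1}$, respectively. At such a $D$ the principal divisor that we added has coefficient zero. The remaining coefficient is nonnegative, because $N_0$ and $N_i$ are effective outside $\partial$ and $\lambda_i\ge1$. Intersecting the three divisors with $C$ gives the required lower bounds.

*Step 4: the Wronskian.* Choose $\zeta_i\in K_{i-1}\smallsetminus K_i$ for $1\le i\le j$, and take Taylor expansions in these coordinates at the generic point. Order the exponents lexicographically, comparing those of $\zeta_j$ first. Let $\Lambda\subset\mathbf N^j$ be the set of lowest exponents in the $K_0$-span of the expansions of the $\phi_l$. Its cardinality is $\dim\mathcal R_j(q)$, and
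$$W=\det(\partial^{\mathbf k}\phi_l)_{\mathbf k\in\Lambda,\,l}\ne0.$$

Put $\kappa_i=\sum_{\mathbf k\in\Lambda}k_i$. A change of the $\zeta_i$ acts triangularly on the monomials. Therefore $W\prod(d\zeta_i)^{\kappa_i}$ is a well-defined rational section of $\sum_i\kappa_i(N_{i-1}-N_i)$. At the generic point of any $D$, we may compute it with étale coordinates $\zeta_i$, algebraic over $K_{i-1}$, one of which defines $D$. This shows that its poles are bounded by $(\sum_l\deg_j\phi_l)L$. Intersecting with $C$ gives
$$\ell_j(q)=\sum_l(q-\deg_j\phi_l)\le\sum_{\mathbf k\in\Lambda}\Big(q-\sum_ik_i(\sigma_{i-1}-\sigma_i)\Big).$$
The right side is at most $q^{j+1}/\big((j+1)!\prod_i(\sigma_{i-1}-\sigma_i)\big)+O(q^j)$, uniformly in the sequence. ∎

These sequences also satisfy $\sigma_{i+1}\ge(1-1/\mu_i)\sigma_i$ for $2\le i\le j-2$. Indeed, either $\mu_i=\lambda_i$, or $\lambda_i=1$ and $\sigma_{i+1}\ge\gamma_{i+1}\ge1/T_i$.

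## 5. The gap below one

Since $n\ge7$, we have $\varepsilon<10^{-26}$. We omit the factor $\tau_1/a_0a_1<1+10^{-25}$, and in the decimal estimates we do not distinguish between $a_i$ and $\tau_i$. These errors are far smaller than the margins below. With this convention, Propositions 4.1 and 4.2 give
$$r_j\le\frac{j!\,(1-w_j)^{j-1}}{\Pi_j}\Big(1+\frac{S_j}{w_j}\Big).\tag{7}$$

**Lemma 5.1.** *Let $\Phi_4=432$, $\Phi_5=620000$, $\Phi_6=u_6/6.73$, and $\Phi_j=u_j/2j$ for $j\ge7$. If $r_j<\Phi_j$, then $T_j\le u_j$.*

*Proof.* We need $\varphi(m)\ge\Phi_j$ for $m>u_j$.

For $j=4$, a counterexample would have exactly four prime factors and be divisible by $210$. But then $\varphi(m)\ge9\cdot48$.

For $j=5$, a counterexample would have exactly seven prime factors, with $m/\varphi(m)>5.2636$ and $m<3.44\cdot10^6$. This leaves $m=30030q$ with $109\le q\le114$, and $m=3416490$. In these cases $\varphi(m)\ge622080$.

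For $j=6$, a counterexample would have at most twelve prime factors, whereas $\prod_{p\le37}p/(p-1)<6.73$.

For $j\ge7$, use $u_j<2^{2^j}$ and the inequality $m/\varphi(m)<1.79\log\log m+2.51/\log\log m$ from [RS, Thm. 15]. ∎

We call a level $j\ge2$ *good* if it is rigid, $T_j\le u_j$, and $\Pi_j\ge6/u_j$. Let $k$ be the largest good level, with $k=1$ if there is none. Since $\tau_n=\varepsilon<1/u_n$, we have the implication
$$\Pi_j\ge6/u_j\ \text{ and }\ \tau_j\ge1/u_j\quad\Longrightarrow\quad j<n\ \text{ and }\ \Pi_{j+1}\ge6/u_{j+1}.\tag{8}$$
In particular, $k<n$ by (4). We will exclude every value of $k$.

**Lemma 5.2.** *Let $C_6=5000$ and $C_J=3J\cdot J!$ for $J\ge7$.*

i) *If $J>k$ and $6\le J\le n$, then $\Pi_J<C_J/u_J$.*

ii) *If $j\ge\max\{k,5\}$ and $\Pi_j\ge1/u_j$, then $S_j\le ja_j+5/u_j$.*

*Proof.* We use descending induction. Suppose that i) holds for all $J>j$. We have $S_j\le\sum_{m\ge1}j^ma_{j+m-1}$, and
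$$a_{j+m-1}^m\le\Pi_{j+m}/\Pi_j<C_{j+m}u_j^{1-2^m}.$$
The terms with $m\ge2$ add up to less than $5/u_j$. This proves ii) for $j$.

Suppose now that $j\ge6$, $j>k$, and $\Pi_j\ge C_j/u_j$. Then $a_{j-1}\ge C_j/u_j$ and $a_j<C_{j+1}/(C_ju_j)$. Hence $\tau_j<w_j$ and $S_j/w_j<0.027$. By (7), $r_j<1.027\,j!\,u_j/C_j<\Phi_j$. Level $j$ is therefore good, a contradiction. ∎

**Lemma 5.3.** *We have $k\le3$.*

*Proof.* Suppose that $k\ge4$. Put $\delta_l=C_{l+2}/6u_l$, so that $\delta_4<1/2$, $\delta_5<0.0055$, and $\delta_6<10^{-7}$.

Consider a rigid level $l\ge k$ with $\Pi_l\ge6/u_l$ and $\gamma_lu_l\ge1$. By (8) and Lemma 5.2, $\tau_{l+1}\le\delta_l\gamma_l$. Proposition 3.3 applies, with $\mu_l\le1/(1-\delta_l)<2$, and level $l+1$ is rigid. We can therefore iterate, starting at $l=k$, for as long as $\gamma_lu_l\ge1$.

We use the following upper bounds $T'_l$ for $T_l$. Start with $T'_k=u_k$, and put
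$$\mu_l=1+g_l/T'_l,\qquad T'_{l+1}=T'_l(T'_l+g_l),\qquad h_l=1+(g_l-1)/T'_l .$$
Then $T'_{l+1}/u_{l+1}\le h_l(T'_l/u_l)^2$ and $\gamma_{l+1}T'_{l+1}\ge g_l\gamma_lT'_l$. Consequently,
$$\gamma_lu_l\ge\prod_{i=k}^{l-1}g_i\,h_i^{-2^{l-1-i}}.\tag{9}$$

Since level $k+1$ is not good, Proposition 3.3 gives $g:=g_k\ge3$. Let $m$ be minimal with $g^m\ge(k+4)!$. If $k=4$, then $m\le10$. In general $2^m\le2(k+4)!$.

If $m\ge3$, then
$$h_k^{2^m}\le\exp\big(2^m(g-1)/u_k\big)\le4.$$
For $k=4$, this holds because $2^m(40320^{1/(m-1)}-1)<2400$ for $3\le m\le10$. For $k\ge5$, it holds because $2^mg<4(k+4)!<u_k$. If $m\le2$, we have $h_k<2$ and $g>200$.

For $i>k$, we claim that $h_i^{2^{m-2}}\le g_i$. If $g_i\ge5$, this follows from $(1-\delta_i)^{-2^{m-2}}\le5$. If $g_i\le5$, it follows from $2^m/u_i<1/4$ and $\exp((g_i-1)/4)\le g_i$.

Thus (9) gives $\gamma_lu_l\ge1$ for all $l\le k+m$. The iteration reaches $J=k+m+1$, and
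$$\prod_{l=k+1}^{J-1}\gamma_lu_l\ge g^mh_k^{1-2^m}\ge(k+4)!/8 .$$

Since $w_{k+1}\ge\tau_k/2\ge a_{k+1}$, Proposition 4.2 and Lemma 5.2 give $\tau_1V_{k+1}\le0.17\,(k+2)!\,u_{k+1}$. Applying Proposition 4.3 repeatedly, we obtain
$$r_J\le\tau_1V_J\le\frac{0.18\,(k+2)!\,u_J}{(k+4)!/8}=\frac{1.44\,u_J}{(k+3)(k+4)} .$$
Finally, $J\le k+2+\log_3(k+4)!$ implies $3J\le(k+3)(k+4)$. So $r_J<\Phi_J$, and level $J$ is good, a contradiction. ∎

**Lemma 5.4.**

i) *If $\tau_4\ge1/200$, then $\tau_2\tau_3\tau_4<(1-\tau_4)^4/5000$.*

ii) *We have $\tau_3<1/6$. If $\gamma_2\ge1/6$, then $\tau_3<0.14$.*

*Proof.* Suppose that i) fails. Since also $\Pi_5\ge\tau_4^3$, we get $\Pi_5>1/6500$. Lemma 5.2 gives $\tau_5<3.1\cdot10^{-6}$ and $S_5<2\cdot10^{-5}$. By (7), $r_5<603000$. Then level 5 is good, a contradiction.

Suppose that ii) fails, so that $\tau_3\ge0.14$. By i), first $\tau_4<0.0103$. Using $\tau_2\ge2\tau_3-\tau_4$, we then get $\Pi_4>1/27$ and $\tau_4<0.0053$.

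For $l\ge5$, Lemma 5.2 gives $a_l^{l-3}<27C_{l+1}/u_{l+1}$. Hence
$$\sum_{l\ge5}\binom{l-2}2M_1(w_l)\le\sum_{l\ge5}\binom{l-2}2(lw_l+a_l)=15a_4+24a_5+40a_6+\cdots<0.086 .$$
By Propositions 4.1 and 4.2,
$$r_4\le\frac{6(1-w_4)^3}{w_4\tau_2\tau_3}\big(M_1(w_4)+0.086\big).$$

If $\tau_3\ge1/6$, the bound $M_1(w_4)\le4w_4+\tau_4$ gives $r_4<300$. If $\gamma_2\ge1/6$, use the last assertion of Proposition 4.2, together with $\tau_2\ge2w_4$ and $w_4>0.1347$. This gives
$$r_4\le\frac{6(1-w_4)^3}{0.14\,w_4}\Big(2.4-\frac{0.057}{w_4}\Big)<408 .$$
In both cases level 4 is good, a contradiction. ∎

**Lemma 5.5.** *Level 2 is good.*

*Proof.* It is enough to show that the geometric generic fiber over $K_2(z)$ is birational to an elliptic curve or to $\mathbf G_m$, with $\vartheta_2$ an invariant form. Indeed, level 2 is then rigid, and $r_2\le2$ gives $T_2\le6$.

*Case 1: $w_2>1/4$.* Modulo terms of order $>1$, we may replace $f\in\mathcal O_2$ by a polynomial of degree $\le3$ in the centered coordinates $\xi_1,\xi_2$. Subtract from $\xi_1$ an affine function of $\xi_2$, so as to make $v(\xi_1)$ maximal.

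Suppose that $v(\xi_1)<w_1$. Then $\bar\xi_1$ and $\bar\xi_2$ satisfy an irreducible nonlinear equation. Since $d\ge2$, its square divides the initial form of our cubic for the weights $v(\xi_1),v(\xi_2)$. This is impossible.

Hence $\bar\xi_1$ and $\bar\xi_2$ are coordinates for $K_0$ over $K_2$, the relative volume form is $d\bar\xi_1\wedge d\bar\xi_2$, and $z$ is a polynomial in them of degree 2 or 3. By Bertini's theorem, the generic fiber is either irreducible or a union of parallel lines. Since $\vartheta_2$ has at most simple poles, the fiber must be a smooth cubic, an irreducible nodal cubic, or a smooth conic with two points at infinity. This settles Case 1.

From now on assume that $w_2\le1/4$. Since $\tau_3<1/6$, we have $w_1>1/3$ and $\tau_2<1/2$. Thus $d=2$. By Lemma 3.2, the discriminant $\Delta$ lies in $K_2[y_2,z]$, and it has degree $2\lambda_1$ in $y_2$. We have $\vartheta_2=\pm dy_2/\sqrt\Delta$.

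*Case 2: $\lambda_1\le2$.* The fiber has the required form, unless $\Delta$ is a constant times a square as a polynomial in $y_2$. In that event its roots are independent of $z$, so $\Delta=a(y_2)(z-z_0)$, and $dy_2/\sqrt a$ has at most simple poles. This gives $\gamma_2\ge1/2$, contradicting (4).

*Case 3: $\lambda_1\ge5/2$.* We show that this case does not occur. Proposition 3.3 gives $\gamma_2\ge0.3$ and $\tau_3\ge\tau_2-w_2\ge0.1$. By Lemma 5.4, $\tau_3<0.14$ and $\tau_4<0.0067$. In particular,
$$w_3>0.16,\qquad 1/w_4-1<9.73,\qquad \tau_1\le\tau_3+w_3+1/4 .$$

Let $j\in\{3,4\}$. Suppose we have coordinates as in Proposition 4.1 with $v(\xi_i)\ge p$ for $i\le3$, and with $v(\xi_4)=w_4$ if $j=4$. Let $v'\le v$ be the monomial valuation with weights $p,p,p$, and also $w_4$ if $j=4$. Then
$$v'(f)\le v(\partial_1^2f)+2p=2\tau_1-1+2p .$$
The ideal $\{v\ge q\}$ contains $\sum_if^i\cdot\{v'\ge q-i\}$. So $V_j$ is at most $v'(f)$ divided by the product of the weights. Put
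$$H(p)=\tau_1(2\tau_1-1+2p)(1-p)^2/p^3 .$$
By Proposition 4.1, $r_3\le H(p)$ if $j=3$, and $r_4\le H(p)(1/w_4-1)$ if $j=4$.

For $j=3$ we may take $p=w_3$. Since $\tau_1\le w_3+0.39$ and $w_3>0.16$, we get $H(w_3)<39.8$. Therefore $T_3\le146$, and $\gamma_3>\tau_4$. By Lemma 3.1, $\mathcal O(B_4)\cap K_3=K_4[y_4]$.

For $j=4$, choose $\xi_1,\xi_2,\xi_3$ of maximal order. If $v(\xi_i)<w_3$, then $\bar\xi_i\in K_3$. So $\bar\xi_i$ is a polynomial in $y_4$, of degree at least two by maximality. By (3) and Lemma 2.2 with $\phi=y_4$, we get $w_4\le v(\xi_i)/2+\tau_4$. We may therefore take
$$p=\min\{w_3,\ 2\tau_3-0.027\}.$$

If $p=w_3$, then $r_4<39.8\cdot9.73<388$. Otherwise we use $\tau_1\le\tau_3+1/2$ and $w_4>\tau_3-0.0067$. The resulting bound decreases with $\tau_3$, and at $\tau_3=0.1$ it gives $r_4<422$. In both cases level 4 is good, a contradiction. ∎

We can now complete the proof of the main result.

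*Proof of Theorem 1.2.* By Lemmas 5.3 and 5.5, we have $k\in\{2,3\}$. Also $\gamma_2\ge1/6$, and $\tau_3<0.14$ by Lemma 5.4.

We first collect three inequalities.

- We have $\tau_4<1/42.5$. Otherwise Lemma 5.2 gives $\tau_5<5.1\cdot10^{-6}$. Then $\tau_3\ge2\tau_4-\tau_5$ gives $\tau_2\tau_3\tau_4>1/5420$, contradicting Lemma 5.4 i).
- We have $\lambda_2\le2$. Otherwise $\lambda_2\ge13/6$, and Proposition 3.3 gives $\tau_3\ge7/78$ and $\tau_4\ge\tau_3-w_3\ge1/78$. This again contradicts Lemma 5.4 i).
- We have $\lambda_3\le2$. If $k=2$, then level 3 is rigid but not good, so $\lambda_2\ge3/2$ and $\gamma_3\ge1/18>2\tau_4$. Proposition 3.3 i) gives the claim. If $k=3$, then $\tau_4<\gamma_3$, and $\lambda_3>2$ would give $\tau_4\ge1/84$ and $\tau_5\ge1/3570$. This contradicts Lemma 5.2 for $J=6$.

Thus level 4 is rigid. If $k=3$, then $\lambda_3\ge15/14$, because level 4 is not good. Proposition 3.3 leaves the following cases, where $T$ is the bound for $T_3$ used to define $\mu_3$.

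| Case | $1-1/\mu_2\ge$ | $T$ | $\mu_3\ge$ | $\gamma_4\ge$ |
|---|---|---|---|---|
| a) $k=2$, $\frac{11}6\le\lambda_2\le2$ | $5/11$ | $66$ | $67/66$ | $1/885$ |
| b) $k=2$, $\frac53\le\lambda_2<\frac{11}6$ | $2/5$ | $54$ | $55/54$ | $1/825$ |
| c) $k=2$, $\frac32\le\lambda_2<\frac53$ | $1/3$ | $48$ | $49/48$ | $1/882$ |
| d) $k=3$ | $1/7$ | $42$ | $15/14$ | $1/630$ |

In cases a) and b), Lemma 5.2 gives $\tau_5<3.5\cdot10^{-5}$ and $\tau_5<0.03\,\gamma_4$.

In cases c) and d), it gives $\tau_5<0.05\,\gamma_4$. Hence level 5 is rigid, and $\gamma_5\ge\gamma_4/(2T^2+1)>1/(4.1\cdot10^6)$. Applying Lemma 5.2 again gives $\tau_6<10^{-9}<0.01\,\gamma_5$.

We apply Proposition 4.4 with $j=5$ in cases a) and b), and with $j=6$ in cases c) and d). Put $\theta_i=\sigma_{i+1}/\sigma_i$. Since the $w_i$ are nonincreasing and $\tau_3<0.14$, we have
$$\tfrac12\le\sigma_1\le0.7134,\qquad\tfrac16\le\sigma_2\le0.427,\qquad\theta_2\le0.8403 .$$
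Furthermore, $\theta_3\le0.99$ in all cases, $\theta_3\le1/2$ in a) and b), and $\theta_4\le0.06$. So all the sequences are strictly decreasing.

The function $(1-\sigma_1)(\sigma_1-\sigma_2)(6\sigma_2)^{j-2}$ is log-concave. Checking the corners of the rectangle shows that it is at least $0.1566$. Since $\tau_1<0.7134$, we obtain
$$r_j\le\tau_1V_j\le4.56\cdot6^{j-2}\max\prod_{i=2}^{j-1}\frac1{(1-\theta_i)\theta_i^{\,j-1-i}} .$$
Here $\theta_i\ge1-1/\mu_i$ for $i\le j-2$. Each factor is largest at an endpoint of the interval allowed for $\theta_i$.

In cases a) and b) we get, respectively,
$$r_5\le\frac{985\cdot8.874\cdot68.02}{0.97}<614000,\qquad r_5\le\frac{985\cdot10.42\cdot56.02}{0.97}<594000 .$$
Both numbers are less than $\Phi_5$.

In cases c) and d), we have $\theta_4\ge1/(\mu_3T^2+1)$. The product of the factors for $i=3$ and $i=4$ is therefore at most
$$\max\Big\{\frac{\mu_3^3}{(\mu_3-1)^2},\,103\Big\}\cdot(\mu_3T^2+3).$$
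The function $\mu^3(\mu T^2+3)/(\mu-1)^2$ decreases on $(1,2]$. So this product is at most $5.78\cdot10^6$ in case c), and at most $456400$ in case d). We get, respectively,
$$r_6\le\frac{5910\cdot40.5\cdot5.78\cdot10^6}{0.99}<1.4\cdot10^{12},\qquad r_6\le\frac{5910\cdot400.2\cdot456400}{0.99}<1.1\cdot10^{12}.$$
Both numbers are less than $\Phi_6>1.58\cdot10^{12}$.

In all four cases we also have $\tau_j<w_j$ and $\Pi_j\ge6/u_j$. Thus level $j$ is good, contradicting $k\le3$. The ideal in Lemma 2.1 does not exist, and the theorem is proved. ∎

## References

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun and T. Peternell, The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. **22** (2013), 201–248.

[Cur] D. R. Curtiss, On Kellogg's Diophantine problem, Amer. Math. Monthly **29** (1922), 380–387.

[dFEM] T. de Fernex, L. Ein and M. Mustață, Shokurov's ACC conjecture for log canonical thresholds on smooth varieties, Duke Math. J. **152** (2010), 93–114.

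[Del] P. Deligne, Théorie de Hodge II, Publ. Math. IHÉS **40** (1971), 5–57.

[FG] O. Fujino and Y. Gongyo, On the moduli b-divisors of lc-trivial fibrations, Ann. Inst. Fourier **64** (2014), 1721–1735.

[FM] O. Fujino and S. Mori, A canonical bundle formula, J. Differential Geom. **56** (2000), 167–188.

[GKKP] D. Greb, S. Kebekus, S. Kovács and T. Peternell, Differential forms on log canonical spaces, Publ. Math. IHÉS **114** (2011), 87–169.

[HMX] C. Hacon, J. McKernan and C. Xu, ACC for log canonical thresholds, Ann. of Math. **180** (2014), 523–571.

[HS] Y. He and V. V. Shokurov, On the gap of thresholds, preprint, arXiv:2610.30020.

[Kol1] J. Kollár, Log surfaces of general type; some remarks, Contemp. Math. **162** (1994), 261–275.

[Kol2] J. Kollár, Singularities of pairs, in *Algebraic geometry, Santa Cruz 1995*, Proc. Sympos. Pure Math. **62**, Amer. Math. Soc., 1997.

[Kol3] J. Kollár, Which powers of holomorphic functions are integrable?, preprint, arXiv:0805.0756.

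[Laz] R. Lazarsfeld, *Positivity in algebraic geometry* II, Springer-Verlag, Berlin, 2004.

[LX] C. Li and C. Xu, Stability of valuations and Kollár components, J. Eur. Math. Soc. **22** (2020), 2573–2627.

[LS] J. Liu and V. V. Shokurov, Optimal bounds on surfaces, preprint, arXiv:2305.19248.

[Mus] M. Mustață, Toward an inductive description of singularities of pairs, J. Algebraic Geom. **20** (2011), 263–293.

[RC] Z. Ran and H. Clemens, A new method in Fano geometry, Internat. Math. Res. Notices (2000), 527–549.

[RS] J. B. Rosser and L. Schoenfeld, Approximate formulas for some functions of prime numbers, Illinois J. Math. **6** (1962), 64–94.

[Sou] K. Soundararajan, Approximating 1 from below using $n$ Egyptian fractions, preprint, arXiv:math/0502247.

[Xu] C. Xu, Finiteness of algebraic fundamental groups, Compos. Math. **150** (2014), 409–414.
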